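# Convex hypersurfaces in the $C^1$ topology and persistent bifurcations of characteristic foliations

Claude

*Autonomous unpublished manuscript*

We show that convex hypersurfaces are not $C^1$-dense in any contact manifold of dimension at least five. They are $C^\infty$-dense in dimension three [Gi1]. In higher dimension they are $C^0$-dense [HH, EP] but not $C^2$-dense [Ch, CH], and to our knowledge the $C^1$ case had remained undecided. We prove moreover that *every* non-convex hypersurface is a $C^1$-limit of hypersurfaces which admit no convex $C^1$-approximation. Two techniques meet in the proof: a minimax of generating functions, whose monotonicity recalls the one-way crossing of separatrices in the tomography of E. GIROUX [Gi2], and the blenders of C. BONATTI and L. DÍAZ [BD], which supply many separatrices.

Part 1 states the theorems and describes the method. Part 2 gathers general lemmas on characteristic foliations. Part 3 studies a model in which an obstruction to convexity survives all $C^1$-small perturbations. Part 4 inserts this model in a given hypersurface.

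## 1 Presentation of the results

Throughout, $(V,\xi=\ker\alpha)$ is a contact manifold of dimension $2n+1\ge5$. Unless otherwise stated, hypersurfaces are smooth, closed, embedded and oriented. A hypersurface is *convex* if some contact vector field is transverse to it; this is a $C^1$-open condition. We call it *$C^1$-robustly non-convex* if it has a $C^1$-neighbourhood containing no convex hypersurface.

### A Approximation by convex hypersurfaces

K. HONDA and Y. HUANG proved that every hypersurface can be made convex by a $C^0$-small isotopy [HH]; a second proof is due to Y. ELIASHBERG and D. PANCHOLI [EP]. J. BREEN showed that a Morse–Smale characteristic foliation implies convexity [Br]. In the opposite direction, J. CHAIDEZ found hypersurfaces with no convex $C^2$-approximation [Ch], and proved with M. HUANG that these are $C^0$-dense [CH]. The first theorem closes the gap between $C^0$ and $C^2$.

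**Theorem 1.1.** *Let $\Sigma\subset V$ be a hypersurface and $O$ an open set meeting $\Sigma$. Some smooth isotopy supported in $O$ carries $\Sigma$ to a $C^1$-robustly non-convex hypersurface.*

For instance, the standard $\mathbf R^5$ contains spheres that cannot be $C^1$-approximated by convex ones.

### B Persistence of bifurcations

In dimension three, non-convex surfaces form a nowhere dense set. In higher dimension the situation is reversed.

**Theorem 1.2.** *Every non-convex hypersurface of $V$ is a $C^1$-limit of $C^1$-robustly non-convex hypersurfaces. In other words, for the $C^1$ topology, the set of non-convex hypersurfaces is the closure of its interior.*

A $C^1$-small perturbation of a hypersurface extends to a $C^1$-small ambient diffeomorphism, whence:

**Corollary 1.3.** *Let $\Sigma\times[0,1]\to V$ be an embedding with a non-convex interior slice. It can be $C^1$-approximated by embeddings for which a whole interval of slices is non-convex, and remains so under all sufficiently $C^1$-small perturbations.*

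We do not decide what happens in the Hölder topologies between $C^0$ and $C^1$.

### C Tomography

In [Gi2], a contact structure on a thickened surface is read as a *film*, the family of characteristic foliations of the slices. Convexity is typically lost through a degenerate closed orbit or through a *retrograde connection*, which runs from a negative saddle to a positive one [Gi2, Proposition 2.4]. The contact condition gives these bifurcations a direction. As the film advances, the holonomy is always displaced to the same side, so two separatrices can cross in only one way [Gi2, Lemmas 2.11 and 2.13].

In higher dimension, the relevant separatrices cut a transversal along Legendrian submanifolds instead of points, and the film moves them by positive isotopies. A hypersurface near $\Sigma$ is squeezed between two nearby frames of a film, so its separatrices ought to lie between theirs. Lemmas 2.5 and 3.3 give an analogous comparison by means of generating functions, however badly the separatrices fold. In dimension three, monotonicity makes a connection disappear at once. Here the monotonicity of a minimax serves to produce one, through the intermediate value theorem.

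### D Blenders

Two Legendrian submanifolds are generically disjoint, so one pair of separatrices is not enough. A blender is a horseshoe whose unstable leaves have heights filling an interval. We use a contact version of the usual affine model [BDV]. The idea of obstructing convexity with a contact blender is due to J. CHAIDEZ [Ch], and a local obstruction by heteroclinic orbits appears in [CH].

The classical proof that blenders persist uses cone fields and requires $C^1$ control of the dynamics. A $C^1$ perturbation of a hypersurface is only a $C^0$ perturbation of its characteristic field, so that proof is unavailable. The new point is that a monotone minimax can replace the cone fields.

## 2 Characteristic foliations in higher dimension

### A Convexity lemma

Let $\beta=\alpha|_\Sigma$ and let $\Omega$ be a positive volume form on $\Sigma$. Define a vector field $X$ and a function $f$ by
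$$\iota_X\Omega=\beta\wedge d\beta^{n-1},\qquad d\beta^n=nf\,\Omega .$$
Then $\beta(X)=0$ and $\mathcal L_X\beta=\iota_Xd\beta=f\beta$. The orbits of $X$ are the *characteristics*. Its zeros, the *singularities*, are the points where $T\Sigma=\xi$. There $f\neq0$, and the sign of $f$ is the sign of the singularity.

If $\phi_t$ is the flow of $X$, the *weight*
$$h_x(t)=\exp\Big(-\int_0^tf(\phi_sx)\,ds\Big)$$
satisfies $(\phi_t^*\beta)_x=h_x(t)^{-1}\beta_x$. It plays the role of the integrating factor in the proof of [Gi2, Lemma 2.13].

**Definition 2.1.** The characteristic through $x$ is *retrograde* if $h_x$ is bounded on $\mathbf R$.

A singularity is never retrograde. In dimension three, retrograde connections and degenerate closed orbits both are. We claim no novelty for the next criterion; its second half is a duality argument in the manner of D. SULLIVAN [Su].

**Lemma 2.2.** *A hypersurface is convex if and only if it has no retrograde characteristic.*

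*Proof.* Let $v$ be a contact vector field and $u=\alpha(v)$. Along $\Sigma$,
$$Xu-fu=(\iota_Xd\alpha-f\alpha)(v).$$
The form $\iota_Xd\alpha-f\alpha$ vanishes on $T\Sigma$. It is nowhere zero on $TV|_\Sigma$: at a regular point its restriction to $\xi$ is non-zero, and at a singularity it equals $-f\alpha$. Hence $\Sigma$ is convex if and only if $Xu-fu$ is nowhere zero for some function $u$.

Suppose that such a $u$ exists. Along a characteristic, $\frac d{dt}(hu)=h\,(Xu-fu)$. So, for some $C$ and all $a<b$,
$$\int_a^bh\,dt\le C\big(h(a)+h(b)\big).$$
If $h$ were bounded, it would be integrable. The right-hand side would then tend to zero along sequences $a\to-\infty$, $b\to+\infty$, which is absurd.

Suppose now that no such $u$ exists. The Hahn–Banach theorem gives a probability measure $\nu$ annihilating all the functions $Xu-fu$. The functions $U_t(x)=h_x(t)$ satisfy $\partial_tU_t=XU_t-fU_t$, so $\int h_x(t)\,d\nu(x)=1$ for all $t$.

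If no characteristic is retrograde, compactness gives $t_0>0$ such that each $h_x$ exceeds $2$ somewhere in $[-t_0,t_0]$. As $h$ is a multiplicative cocycle, each $h_x$ exceeds $2^j$ somewhere in $[-jt_0,jt_0]$. Since $f$ is bounded,
$$\int_{-jt_0}^{jt_0+1}h_x(t)\,dt\ge c\,2^j$$
with $c>0$ independent of $x$ and $j$. Integrating against $\nu$ gives $2jt_0+1\ge c\,2^j$, which fails for large $j$. □

### B Holonomy lemma

Put $m=n-1\ge1$, and let $Y=J^1\mathbf R^m$, with coordinates $y=(q,p,z)$ and contact form $\alpha_0=dz-p\cdot dq$. All contact maps preserve coorientations. The *factor* of such a map $\psi$ is the function $\kappa>0$ defined by $\psi^*\alpha_0=\kappa\alpha_0$. A Hamiltonian $G(y,t)$ generates the contact isotopy
$$\dot q=-G_p,\qquad \dot p=G_q+pG_z,\qquad \dot z=G-p\cdot G_p,\qquad \tfrac d{dt}\log\kappa=G_z. \tag{$*$}$$

**Definition 2.3.** A contactomorphism of $Y$ is *$\varepsilon$-small* if it is the time-one map of a compactly supported contact isotopy $\psi^t$, with $\psi^0=\mathrm{id}$, whose Hamiltonian and factors satisfy everywhere
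$$|G|\le\varepsilon,\qquad|\psi^t(y)-y|\le\varepsilon,\qquad|\log\kappa_t|\le\varepsilon .$$

By $(*)$, these bounds hold if $G$ is $C^1$-small enough with support in a fixed compact set. For $\varepsilon\le1/2$, the composite of two $\varepsilon$-small maps is $3\varepsilon$-small.

A *transversal* is an embedding of an open set $T\subset Y$ into $\Sigma$ which is transverse to $X$ and pulls $\beta$ back to a positive multiple of $\alpha_0$. By Darboux's theorem, one passes through each regular point. A *holonomy* is a map between open subsets of transversals obtained by following $X$ for a smoothly varying positive time. It is a contact map. Its factor is the inverse of the weight, up to a ratio which is bounded above and below on compact parts of the transversals.

Flowing a small transversal gives a *flow box* $T\times[0,1]$ on which $\ker\beta=\ker\alpha_0$. By the neighbourhood theorem for hypersurfaces [Ge, §2.5], a neighbourhood of the box in $V$ is contactomorphic to a neighbourhood of $\{\tau=0\}$ in
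$$\big(T\times[0,1]\times\mathbf R,\ \alpha_0-\tau\,dt\big).$$
As with any application of Moser's method, such coordinates can be prescribed near the two ends of the box.

**Lemma 2.4.**
**a)** *The holonomy of the graph $\tau=G(y,t)$ from $t=0$ to $t=1$ is the time-one map of the Hamiltonian $G$.*

**b)** *Consider finitely many holonomies $F_i$ between transversals of $\Sigma$, each defined near a compact set $D_i$, and let $\varepsilon>0$. Every hypersurface $C^1$-close enough to $\Sigma$ has corresponding transversals and holonomies equal to $\psi_i\circ F_i$ on $D_i$, where $\psi_i$ is $\varepsilon$-small.*

**c)** *Let $M$ be a contactomorphism of $Y$, let $D$ be compact and let $\varepsilon>0$. Every contact embedding $C^\infty$-close enough to $M$ on a fixed neighbourhood of $D$ equals $\psi\circ M$ on $D$, where $\psi$ is $\varepsilon$-small.*

*Proof.* **a)** The form induced on the graph is $\beta_G=\alpha_0-G\,dt$. If $X_G$ is the field $(*)$, then $W=\partial_t+X_G$ satisfies $\beta_G(W)=0$ and $\iota_Wd\beta_G=G_z\beta_G$. So $W$ directs the characteristics.

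**b)** Shrink the transversals slightly and fix coordinates $(y,t,\tau)$ around each, the transversal being $\{t=\tau=0\}$. A nearby hypersurface $\Sigma'$ is a graph there. Its slice $t=0$, parametrized by $y$, is a transversal of $\Sigma'$.

The orbits defining $F_i$ form an immersed flow box $U\times[0,1]$, where $U$ is a neighbourhood of $F_i(D_i)$ and each orbit is labelled by its arrival point. Near $t=1$, use the coordinates fixed around the target. Near $t=0$, use those around the source, composed with $(y,t,\tau)\mapsto(F_i^{-1}(y),t,\kappa(y)\tau)$, where $\kappa$ is the factor of $F_i^{-1}$. Extend these coordinates along the box.

Over a smaller neighbourhood of $F_i(D_i)$, the hypersurface $\Sigma'$ pulls back to the graph of a $C^1$-small function. Multiply it by a fixed cut-off equal to $1$ near $F_i(D_i)$. By $(*)$, the orbits starting in $F_i(D_i)$ stay where the cut-off is $1$, and a) applies.

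**c)** A contact map near the identity has a Legendrian graph near the diagonal of $Y\times Y\times\mathbf R$. In a standard neighbourhood of that diagonal, this graph is the 1-jet of a small function. Apply this to the given embedding composed with $M^{-1}$. Multiplying the function by $t$ and by a fixed cut-off yields the required isotopy. □

### C Crossing lemma

Let $\mathscr L$ be the set of Legendrian submanifolds $\psi(j^1u)\subset Y$, where $u$ is an affine function on $\mathbf R^m$ and $\psi$ is the end of a compactly supported contact isotopy. A *path* in $\mathscr L$ is obtained by varying $u$ and $\psi$ smoothly, with supports in a fixed compact set. It is *positive* at a point of $L_t$ if $\alpha_0$ is positive on its velocity there.

The next lemma resembles [Gi2, Lemma 2.13]. The minimax it uses, and its monotonicity, are classical in the theory of generating functions [Vi, Bh, CN]. What matters here is that positivity is needed only over $q=0$.

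**Lemma 2.5.** *There is a function $\operatorname{ht}:\mathscr L\to\mathbf R$, continuous along paths, with the following properties.*

**a)** *Each $L\in\mathscr L$ contains a point where $q=0$ and $z=\operatorname{ht}(L)$.*

**b)** *If a path $L_t$ is positive at every point of $L_t\cap\{q=0\}$ for all $t$, then $\operatorname{ht}(L_t)$ is non-decreasing.*

*Proof.* We use the existence theorem of Chaperon and Chekanov [Cp, Ck] and the uniqueness theorem of Viterbo and Théret [Vi, Th], in the Legendrian form stated in [Sa, §3]. The images of the zero section of $J^1\mathbf S^m$ under a contact isotopy admit a smooth family of generating functions quadratic at infinity. Two such functions for the same submanifold differ by stabilizations and a fibred diffeomorphism.

Subtract $u$, compactify $\mathbf R^m$, apply this result, and add $u$ back. We obtain
$$L=\{(q,\partial_qS,S)\mid\partial_\zeta S(q,\zeta)=0\},$$
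where $S(0,\cdot)$ is, outside a compact subset of some $\mathbf R^d$, a non-degenerate quadratic form plus a constant. Write $S^a$ for the sublevel sets of $S(0,\cdot)$. The homology $H_*(\mathbf R^d,S^{-\infty};\mathbf Z/2)$ has rank one. Let $\operatorname{ht}(L)$ be the infimum of the numbers $a$ for which its generator comes from $(S^a,S^{-\infty})$.

This number is independent of $S$, varies continuously along paths, and is a critical value of $S(0,\cdot)$. This gives a).

Along a path, $\alpha_0$ takes the value $\partial_tS_t$ on the velocity. The hypothesis of b) therefore says that $\partial_tS_t>0$ at all critical points of $S_t(0,\cdot)$. Hence, for a large constant $C$,
$$\partial_tS_t+C\,|\nabla_\zeta S_t|^2>0\quad\text{everywhere over } q=0 .$$
For $t<t'$, the backward flow of $C\nabla_\zeta S_t$ thus sends $S_{t'}^a$ into $S_t^a$ for all $a$, and it respects the generator. So $\operatorname{ht}(L_t)\le\operatorname{ht}(L_{t'})$. □

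### D Capture lemma

This lemma and the next are needed only for Theorem 1.2.

**Lemma 2.6.** *Let $\sigma$ be a compact segment of a non-singular characteristic whose forward continuation tends to the set $P$ of positive singularities. There is an arbitrarily $C^1$-small perturbation of $\Sigma$, supported arbitrarily near $P$ and away from $\sigma$, after which this continuation spirals onto a closed characteristic and has bounded weight in positive time.*

*Proof.* Near $P$, the form $\omega=d\beta$ is symplectic and the Reeb field is transverse to $\Sigma$. Its flow gives coordinates in which $\alpha=\beta+ds$. The characteristics of the graph $s=g$ are directed by the field $Z_g$ defined by $\iota_{Z_g}\omega=\beta+dg$, and the weight decreases along them. The field $Z=Z_0$ vanishes on $P$.

Fix a metric and a small $r>0$. Take a point $x$ on the continuation of $\sigma$, near $P$, with $|Z(x)|<r$. Since $n\ge2$, an arc of the characteristic around $x$ lies in an $\omega$-isotropic 2-disc $\Delta$. Choose coordinates $(y_1,y_2,y')$ centred and orthonormal at $x$, in which $\Delta=\{y'=0\}$ and the characteristic is the oriented $y_1$-axis. Take $\rho$ so small that $|Z|<2r$ on the ball of radius $\rho$, and that this ball meets the orbit from $\sigma$ to $x$ only along the half-axis $y_1\le0$.

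Choose a field $W$ tangent to $\Delta$, of size $O(r)$, equal to $Z$ on that half-axis, such that the forward orbit of $x$ stays within distance $\rho/2$ of $x$ and spirals onto a closed orbit. Consider along $\Delta$ the form
$$\vartheta=\iota_W\omega-\beta=\iota_{W-Z}\,\omega .$$
It is $O(r)$ and vanishes on the half-axis. Its restriction to $T\Delta$ is $-\beta$, which is closed there. Let $g_0$ be the primitive on $\Delta$ vanishing at $x$, so that $g_0=O(r\rho)$. Set
$$g=\chi\big(|y|/\rho\big)\Big[g_0(y_1,y_2)+\chi\big(|y'|/\rho'\big)\sum_jy'_j\,\vartheta_{(y_1,y_2)}(\partial_{y'_j})\Big],$$
where $\chi$ equals $1$ on $[0,1/2]$ and is supported in $[0,1[$.

For $\rho'$ small enough, $g$ is $O(r)$ in the $C^1$ norm. Both $g$ and $dg$ vanish along the half-axis, so the incoming orbit is unchanged. Finally, $dg=\vartheta$, that is $Z_g=W$, on the part of $\Delta$ within distance $\rho/2$ of $x$. □

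### E Transport lemma

Let $\mathcal A$ be the group of contactomorphisms of $Y$ which have constant factor and cover an affine map of the $(q,p)$-space. The elements of factor $1$ form a connected subgroup, generated by Hamiltonians of degree at most two in $(q,p)$. For $x=(a,b,c)\in Y$ and $\delta>0$, define $\theta_x\in\mathcal A$ by
$$\theta_x(q,p,z)=(a+\delta q,\ b+\delta p,\ c+\delta^2z+\delta\,b\cdot q).$$
Its factor is $\delta^2$. If $\rho$ is a contact germ at $x$, Taylor's formula shows that
$$\theta_{\rho(x)}^{-1}\circ\rho\circ\theta_x\longrightarrow\hat\rho\in\mathcal A\qquad(\delta\to0) \tag{$**$}$$
smoothly on compact sets. The factor of $\hat\rho$ is that of $\rho$ at $x$. Below, "projection" means projection to the $(q,p)$-space.

**Lemma 2.7.** *Let $T$ be a neighbourhood of $0$ in $Y$. There is a constant $C$ such that the following holds for all small $r>0$. Suppose given:*

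- *distinct points $x,x'$ of norm less than $r$, and a finite set $E$ containing neither;*
- *compact sets $K_0,\dots,K_l$ with convex and disjoint projections;*
- *maps $\varphi_1,\dots,\varphi_l\in\mathcal A$ of factor $1$ such that the sets $\varphi_j(K_j)$ have disjoint projections.*

*Then, for all small $\delta$, there is a Hamiltonian $G(y,t)$ of $C^1$ norm at most $C\sqrt r$, compactly supported in $T\times\,]0,1[$ and vanishing on a neighbourhood of $E$ independent of $\delta$, whose time-one map $\psi$ satisfies*
$$\psi\circ\theta_{x'}=\theta_{x'}\ \text{ on }K_0,\qquad\psi\circ\theta_{x'}=\theta_x\circ\varphi_j\ \text{ on }K_j\quad(j\ge1).$$

*Proof.* Join $x'$ to $x$ by an embedded arc $\gamma$ tangent to $\ker\alpha_0$, avoiding $E$, of length $O(\sqrt r)$. Choose $R$ such that, for small $\delta$, the sets $\theta_{\gamma(t)}(\varphi_jK_j)$ lie within distance $R\delta$ of $\gamma(t)$. The isotopy has three stages, each stationary near its ends.

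**1)** We move each $K_j$, $j\ge1$, to $\varphi_j(K_j)$, and translate $K_0$ far away in the direction opposite to the initial direction of $\gamma$. This can be done by paths in $\mathcal A$ of factor $1$ which keep the projections disjoint.

Indeed, pick a point $e_j$ in each projection and translate that projection by $(s-1)e_j$, for $s\ge1$. Up to a homothety this contracts each convex set within itself, so they stay disjoint. Once far apart, they can be moved and transformed symplectically at will. The same process, reversed, leads to the final positions. Translations in $z$ adjust the lifts.

This motion is generated by a compactly supported function $G_0(q,p,t)$. Conjugation by $\theta_{x'}$ turns it into a function independent of $z$, of size $O(\delta^2)$, with derivatives $O(\delta)$. Cut it off in $z$ at a distance of order $\delta$ from $x'$. Its $C^1$ norm remains $O(\delta)$.

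**2)** Write $\gamma(t)=(a,b,c)(t)$, with speed $O(\sqrt r)$. Since $\dot c=b\cdot\dot a$, the isotopy $\theta_{\gamma(t)}\circ\theta_{x'}^{-1}$ has Hamiltonian
$$\dot b\cdot(q-a)-\dot a\cdot(p-b).$$
Multiply it by $\chi\big(|y-\gamma(t)|/2R\delta\big)$, with $\chi$ as in Lemma 2.6. The spatial derivatives of the product are $O(\sqrt r)$ and its time derivative is $O(r)$, with constants independent of $R$, up to terms tending to zero with $\delta$.

This stage carries the sets of index $j\ge1$ to their destination. For small $\delta$, its support avoids both $E$ and the displaced copy of $K_0$.

**3)** We return $K_0$ to its place as in stage 1. The other sets are now near $x$, outside the support. □

## 3 A model with persistent connections

### A The model

Fix numbers $0<\lambda<1<\mu$ and an integer $k\ge2/\lambda$. Put $s_i=-1+2i/k$ for $0\le i\le k$. Choose distinct non-zero points $a_1,\dots,a_k\in\mathbf R^m$ of norm at most $1/2$, and a large number $\Lambda\ge4\mu$.

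For $i\in\{1,\dots,k,0,+\}$, define $M_i\in\mathcal A$ by
$$M_i(q,p,z)=\Big(Q,\ \frac{\lambda_i}{\Lambda}\,p+b_i,\ \lambda_iz+b_i\cdot Q+c_i\Big),\qquad Q=\Lambda(q-a_i).$$
Its factor is $\lambda_i$. We regard these maps as acting between two copies $Y_-$ and $Y_+$ of $Y$, with the following data.

| $i$ | source and target | $\lambda_i$ | $a_i$ | $b_i$ | $c_i$ |
|---|---|---|---|---|---|
| $1,\dots,k$ | $Y_-\to Y_-$ | $\lambda$ | $a_i$ | $\lambda a_i/2$ | $s_i-1/k$ |
| $0$ | $Y_-\to Y_+$ | $1$ | $0$ | $b_1$ | $0$ |
| $+$ | $Y_+\to Y_+$ | $\mu$ | $0$ | $0$ | $0$ |

In the source of $M_i$, take the box
$$D_i=\Big\{|q-a_i|\le\frac1\Lambda,\ |p|\le1,\ |z|\le\frac2{1-\lambda}\Big\}.$$
We choose $\Lambda$ so large that the boxes lying in the same copy of $Y$ have disjoint ranges in $q$, and the images $M_i(D_i)$ lying in the same copy have disjoint ranges in $p$. This is where $m\ge1$ is needed.

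**Definition 3.1.** A hypersurface *contains the model up to $\varepsilon$* if it has two transversals, parametrized by open subsets of $Y_-$ and $Y_+$, and for each $i$ a holonomy which is defined near $D_i$ and equals $\psi_i\circ M_i$ on $D_i$, with $\psi_i$ $\varepsilon$-small.

**Proposition 3.2.** *There is $\varepsilon>0$, depending only on the model, such that a hypersurface containing the model up to $\varepsilon$ is not convex. A hypersurface containing it up to $\varepsilon/3$ is $C^1$-robustly non-convex.*

We fix
$$\eta=\min\Big(\frac\lambda4,\frac{\mu-1}2\Big),\qquad0<\varepsilon<\frac\eta2,\qquad\lambda e^\varepsilon<1<\mu e^{-\varepsilon}.$$
In the rest of this part, $F_i=\psi_i\circ M_i$ with $\psi_i$ $\varepsilon$-small. These are global contactomorphisms of $Y$. They preserve $\mathscr L$ and its paths.

### B Comparison lemma

Since $\varepsilon\le1/4$ and $\Lambda\ge4$, the formula for $Q$ gives
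$$|q(F_i(y))|\le\tfrac34\quad\Longrightarrow\quad|q(M_i(y))|\le1,\quad|q(y)-a_i|\le\tfrac1\Lambda,\quad|q(y)|\le\tfrac34. \tag{$\dagger$}$$
Let $H_s=\{p=0,\ z=s\}\in\mathscr L$. Then $\operatorname{ht}(H_s)=s$, and $M_i(H_s)$ is the 1-jet of the function
$$u_{i,s}(q)=\lambda_is+c_i+b_i\cdot q .$$

**Lemma 3.3.** *Let $\Phi$ be a composite of maps $F_j$, possibly the identity. If $u_{i,s}\ge s'+\eta$ on the unit ball, then*
$$\operatorname{ht}\big(\Phi F_i(H_s)\big)\ge\operatorname{ht}\big(\Phi(H_{s'})\big).$$
*If $u_{i,s}\le s'-\eta$ on the unit ball, the opposite inequality holds.*

*Proof.* Let $\psi^t$ be an isotopy showing that $\psi_i$ is $\varepsilon$-small. The path
$$L_t=\psi^t\Big(j^1\big((1-t)s'+t\,u_{i,s}\big)\Big)$$
joins $H_{s'}$ to $F_i(H_s)$. At the point $\psi^t(y)$ of $L_t$, the value of $\alpha_0$ on the velocity is
$$G(\psi^t(y),t)+\kappa_t(y)\,\big(u_{i,s}(q(y))-s'\big).$$

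Suppose that $\Phi$ sends this point into $\{q=0\}$. Repeated use of $(\dagger)$ gives $|q(\psi^t(y))|\le3/4$, hence $|q(y)|\le1$. In the first case of the statement, the value above is therefore at least $-\varepsilon+e^{-\varepsilon}\eta>0$. So the path $\Phi(L_t)$ is positive over $q=0$, and Lemma 2.5 applies. In the second case the reversed path is positive over $q=0$. □

### C Construction of a retrograde characteristic

*Proof of Proposition 3.2.* The second statement follows from the first and Lemma 2.4 b). To prove the first, say that a composite $\Phi$ *crosses* if
$$\operatorname{ht}\big(\Phi(H_{-1})\big)\le0\le\operatorname{ht}\big(\Phi(H_1)\big).$$

**Assertion.** *For each $N$, the map $F_+^NF_0$ crosses. If $\Phi$ crosses, so does $\Phi F_i$ for some $i\in\{1,\dots,k\}$.*

*Proof.* We have $u_{+,1/2}=\mu/2\ge1/2+\eta$. By Lemma 3.3, the sequence $\operatorname{ht}(F_+^j(H_{1/2}))$ is non-decreasing, so it stays at least $1/2$. On the unit ball, $u_{0,1}\ge3/4\ge1/2+\eta$. Therefore $\operatorname{ht}(F_+^NF_0(H_1))\ge1/2$. Symmetrically, $\operatorname{ht}(F_+^NF_0(H_{-1}))\le-1/2$.

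If $\Phi$ crosses, there is an index $i\in\{1,\dots,k\}$ with
$$\operatorname{ht}\big(\Phi(H_{s_{i-1}})\big)\le0\le\operatorname{ht}\big(\Phi(H_{s_i})\big).$$
Since $1/k\le\lambda/2$ and $|b_i|\le\lambda/4$, we have on the unit ball
$$u_{i,-1}\le s_{i-1}-\lambda/4,\qquad u_{i,1}\ge s_i+\lambda/4 .$$
Lemma 3.3 now shows that $\Phi F_i$ crosses. □

For each $N$, we thus obtain a crossing composite
$$\Phi=F_+^NF_0F_{i_{-1}}\cdots F_{i_{-N}},\qquad i_{-1},\dots,i_{-N}\in\{1,\dots,k\}.$$
By continuity, $\operatorname{ht}(\Phi(H_s))=0$ for some $s\in[-1,1]$. Put $i_0=0$, and $i_j=+$ for $j\ge1$. Lemma 2.5 a) provides points $y_j=(q_j,p_j,z_j)$ with
$$y_{j+1}=F_{i_j}(y_j)\quad(|j|\le N),\qquad p_{-N}=0,\quad|z_{-N}|\le1,\qquad q_{N+1}=0,\quad z_{N+1}=0 .$$
We check that $y_j\in D_{i_j}$ for $|j|\le N$.

- Starting from $q_{N+1}=0$ and going backwards, $(\dagger)$ gives $|q_j-a_{i_j}|\le1/\Lambda$.
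- Going forwards, $|p_{j+1}|\le\frac14|p_j|+\frac14+\varepsilon$. Hence $|p_j|\le1$.
- For $j<0$, we have $|z_{j+1}|\le\lambda|z_j|+1+\frac14+\varepsilon\le\lambda|z_j|+2$. Hence $|z_j|\le2/(1-\lambda)$ for $j\le0$.
- For $j\ge1$, we have $|z_j|\le(|z_{j+1}|+\varepsilon)/\mu$. Since $\varepsilon\le\mu-1$ and $z_{N+1}=0$, this gives $|z_j|\le1$.

Let $N$ tend to infinity. The boxes are compact and finite in number, so a diagonal extraction gives a sequence
$$y_j\in D_{i_j},\qquad y_{j+1}=F_{i_j}(y_j)\qquad(j\in\mathbf Z),$$
with $i_j\in\{1,\dots,k\}$ for $j<0$, $i_0=0$, and $i_j=+$ for $j>0$.

On the boxes, the maps $F_i$ are holonomies. The points $y_j$ therefore lie on one characteristic, and the times between consecutive ones are bounded above and below. The factor of each step is at most $\lambda e^\varepsilon<1$ for $j<0$, and at least $\mu e^{-\varepsilon}>1$ for $j>0$. The weight thus tends to zero in both directions. The characteristic is retrograde, and Lemma 2.2 concludes. □

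## 4 Proofs of the theorems

### A Approximation by convex hypersurfaces

*Proof of Theorem 1.1.* Take any model, say with $\lambda=1/2$ and $\mu=2$. Identify $Y_-$ with $Y$, and identify $Y_+$ with $Y$ by a large translation in $q$. The maps $M_i$ then define a single contact embedding of a disjoint union of slightly enlarged boxes.

This embedding is isotopic to the inclusion through contact embeddings. Indeed, each box is contracted within itself by the contact maps
$$(q,p,z)\mapsto\big(a_i+s(q-a_i),\,sp,\,s^2z\big),\qquad0<s\le1 .$$
This reduces the question to arbitrarily small boxes. These can be moved without meeting one another, and matched by the contact disc theorem [Ge, §2.6]. By isotopy extension, there is a compactly supported Hamiltonian $G$, vanishing near $t=0$ and $t=1$, whose time-one map equals $M_i$ near each $D_i$.

Let $B\subset Y$ be a large closed ball whose interior contains the support of $G$ and all the boxes. Let $\Pi$ be the graph of $G$ over $B\times\mathbf S^1$ in
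$$\big(Y\times\mathbf S^1\times\mathbf R,\ \alpha_0-\tau\,dt\big).$$
By Lemma 2.4 a), this hypersurface with boundary contains the model exactly.

Shrink $O$ to a ball meeting $\Sigma$ in a standard disc, and choose an isotropic circle in $O$. Its conformal symplectic normal bundle is trivial. It therefore has a neighbourhood contactomorphic to a neighbourhood of the circle $\{y=0,\ \tau=0\}$ above [Ge, §2.5]. For small $\delta$, the contact scaling
$$(q,p,z,t,\tau)\mapsto(\delta q,\delta p,\delta^2z,t,\delta^2\tau)$$
brings $\Pi$ into that neighbourhood. So we may regard $\Pi\cong\mathbf S^1\times B^{2n-1}$ as a subset of $O$.

Let $\Pi_0$ be a tubular neighbourhood in $\Sigma$ of a circle in $\Sigma\cap O$. The cores of $\Pi_0$ and $\Pi$ are isotopic in $O$, since $\dim O\ge5$. The normal vector fields of the two hypersurfaces along these cores are homotopic, since $\mathbf S^{2n-1}$ is simply connected. By uniqueness of tubular neighbourhoods, a smooth isotopy supported in $O$ takes $\Pi_0$ onto $\Pi$.

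The image of $\Sigma$, suitably oriented, contains the model. It is $C^1$-robustly non-convex by Proposition 3.2. □

### B Persistence of bifurcations

*Proof of Theorem 1.2.* Let $\Sigma$ be non-convex. By Lemma 2.2, it has a retrograde characteristic. We make finitely many perturbations, each arbitrarily $C^1$-small.

**1) Finding returns.** Suppose that the forward half of the characteristic has a regular limit point. Fix a flow box $T_+\times[0,1]$ whose entry face is centred at that point, and then a small number $r_+>0$. The characteristic enters the box at times tending to $+\infty$, at points tending to $0$.

The weights at these entries, normalized with $\alpha_0$, are bounded. They cannot be multiplied by at least $e^{r_+}$ at every step. So there are two entries, at $w$ and later at $w'$, with $|w|,|w'|<r_+$, such that the holonomy from $w$ to $w'$ has factor greater than $e^{-r_+}$.

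Likewise, suppose that the backward half has a regular limit point. We get a box $T_-\times[0,1]$, a small $r_->0$, and two entries, at $x$ and later at $x'$, with $|x|,|x'|<r_-$ and holonomy factor less than $e^{r_-}$. Limit sets being invariant, the two boxes can be taken disjoint.

We treat first the ends which have a regular limit point. If the forward half has none, its limit set is a connected set of singularities. These are positive because the weight is bounded. Apply Lemma 2.6, away from any box and any segment already chosen. The forward half then has regular limit points and bounded weight, and we proceed as above. The backward half is handled in the same way, after reversing the orientation of $\Sigma$.

In all cases we obtain a compact segment of characteristic passing through $x,x',w,w'$ in this order. Each number $r_\pm$ is chosen after its box, and is as small as we wish.

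We may assume the segment embedded. If it closes up, a $C^\infty$-small perturbation just before the first closing point opens it. After finitely many repetitions it is embedded, and the strict inequalities above still hold. Let $E_\pm\subset T_\pm$ be the finite sets of its other entry points.

**2) Adjusting the factors.** Write $x=(a,b,c)$. In the second half of the box $T_-\times[0,1]$, insert the Hamiltonian
$$-r_-\big(z-c-b\cdot(q-a)\big),$$
multiplied by a bump function of $t$ with integral one and by a cut-off in a small Euclidean ball about $x$. Choose this ball to avoid $x'$ and $E_-$. The $C^1$ norm is $O(r_-)$, whatever the radius. By $(*)$, the flow fixes $x$ and has factor $e^{-r_-}$ there. Do the same at $w$, with factor $e^{r_+}$.

From now on, the flow boxes are the first halves of the old ones. The segment defines holonomy germs
$$\rho_-:(T_-,x)\to(T_-,x'),\qquad\rho_0:(T_-,x')\to(T_+,w),\qquad\rho_+:(T_+,w)\to(T_+,w').$$
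The factors of $\rho_-$ and $\rho_+$ at their base points are numbers $\lambda<1$ and $\mu>1$. Build the model of Part 3 with these two numbers, and let $D_i'$ be slight enlargements of its boxes. With the notation of $(**)$, put $A=\hat\rho_0M_0^{-1}\in\mathcal A$.

**3) Inserting the model.** In the first flow box, apply Lemma 2.7 with
$$K_j=D_j'\quad(0\le j\le k),\qquad\varphi_j=\hat\rho_-^{-1}M_j\quad(1\le j\le k),\qquad E=E_- .$$
The maps $\varphi_j$ have factor $1$. Replace the box by the graph of the resulting Hamiltonian.

In the second flow box, apply the lemma with $w,w'$ in the roles of $x',x$, and with
$$K_0=AM_0(D_0'),\qquad K_1=AM_+(D_+'),\qquad\varphi_1=\hat\rho_+AM_+^{-1}A^{-1},\qquad E=E_+ .$$
Again $\varphi_1$ has factor $1$. Insert the time-reversed Hamiltonian $-G(y,1-t)$, whose time-one map is $\psi^{-1}$.

These perturbations have $C^1$ norm $O(\sqrt{r_\pm})$, with constants independent of the model and of $\delta$. For small $\delta$, they do not affect the intermediate passages of the orbits below, which take place near $E_\pm$.

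As transversals, take $\theta_{x'}$ on the entry face of the first box and $\theta_wA$ on the exit face of the second. For small $\delta$, the new hypersurface has the following holonomies, defined on fixed neighbourhoods of the boxes:
$$\begin{aligned}
&\big(\theta_{x'}^{-1}\rho_-\theta_x\big)\,\hat\rho_-^{-1}M_j&&\text{near }D_j,\quad1\le j\le k,\\
&A^{-1}\big(\theta_w^{-1}\rho_0\theta_{x'}\big)&&\text{near }D_0,\\
&A^{-1}\varphi_1^{-1}\big(\theta_{w'}^{-1}\rho_+\theta_w\big)A&&\text{near }D_+ .
\end{aligned}$$
By $(**)$, they converge smoothly to $M_j$, $M_0$ and $M_+$ as $\delta\to0$. By Lemma 2.4 c), for small $\delta$ the hypersurface contains the model up to $\varepsilon/3$. It is therefore $C^1$-robustly non-convex by Proposition 3.2. □
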